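# Finitely many physical measures with open basins for a dense open set of partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any closed manifold, consider the diffeomorphisms with a strong unstable bundle, with no assumption on the remaining directions. We prove that in a $C^1$-open and dense subset of them, every $C^2$ diffeomorphism has finitely many physical measures. These are hyperbolic SRB measures, and their basins are open modulo null sets and cover almost every point. Thus Palis' conjecture on finitely many physical measures holds for this class in the $C^1$ topology, and Kan's intermingled basins are nowhere dense in it.

## 1. Introduction

Kan [K] found open sets of partially hyperbolic diffeomorphisms of $\mathbb T^2\times[0,1]$ with two attractors whose basins are intermingled. He contrasted this with the setting without an invariant boundary, where basins "typically seem to be open sets". Palis [P] conjectured that a dense set of systems has finitely many physical measures whose basins cover almost every point. We prove both statements for partially hyperbolic diffeomorphisms.

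Let $M$ be a closed manifold of dimension $d$, and fix $u\ge1$. Let $\mathrm{PH}\subset\mathrm{Diff}^1(M)$ be the open set of diffeomorphisms with a dominated splitting $TM=E^u\oplus E^{cs}$, where $E^u$ is uniformly expanded and has dimension $u$. Nothing is assumed about $E^{cs}$. In particular, robust homoclinic tangencies are allowed.

An open set $U$ is *trapping* if $f(\overline U)\subset U$. A *quasi-attractor* is a chain recurrence class that is an intersection of trapping sets. A set is *$u$-saturated* if it is a union of strong unstable leaves.

**Theorem A.** *There is a $C^1$-open and dense set $\mathcal O\subset\mathrm{PH}$ such that every $f\in\mathcal O$ has the following properties.*

1. *It has finitely many quasi-attractors. They have disjoint trapping neighborhoods $U_1,\dots,U_s$, and Lebesgue almost every orbit enters one of these.*
2. *If $f$ is $C^2$, each $U_i$ carries an ergodic hyperbolic SRB measure $\mu_i$. For almost every $x$ in the open set $\bigcup_n f^{-n}U_i$,*
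$$\frac1n\sum_{j<n}\delta_{f^jx}\to\mu_i\qquad\text{and}\qquad\omega(x)=\operatorname{supp}\mu_i .$$

So for $C^2$ maps in $\mathcal O$, the attractors in Kan's sense are the sets $\operatorname{supp}\mu_i$, and no two basins are intermingled.

**Theorem B.** *For $C^1$-generic $f\in\mathrm{PH}$, the quasi-attractors are homoclinic classes, and they are exactly the minimal nonempty compact invariant $u$-saturated sets. In particular, if $f$ is transitive, every strong unstable leaf has a dense orbit.*

**Theorem C.** *Let $2\le r\le\infty$. For a $C^r$-generic transitive Anosov diffeomorphism in $\mathrm{PH}$, the SRB measure is the only Gibbs $u$-state.*

### Previous results

Finiteness of physical measures was known under hypotheses on the center:

- mostly contracting [BV] or mostly expanding [ABV] center;
- nonvanishing or definite signs of the center exponents of Gibbs $u$-states [HYY, MC, X1];
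- expansion on average [X2].

It was known generically for partially hyperbolic surface endomorphisms (Tsujii [T]) and for certain systems with compact one-dimensional center leaves [VY].

For splittings $E^u\oplus E^c\oplus E^s$ with $\dim E^c=1$, Crovisier, Potrie and Sambarino [CPS] proved that finiteness of quasi-attractors holds on a $C^1$-open and dense set; see also [CYZ]. Ures and Vásquez [UV] proved that intermingled hyperbolic physical measures are not robust among partially hyperbolic diffeomorphisms of $\mathbb T^3$. For minimality and for uniqueness of Gibbs $u$-states with low-dimensional center, see [BDU, ACW, ALMS, COP].

To my knowledge, Theorem A(2) is new even in dimension three with one-dimensional center, and the other statements are new for centers of arbitrary dimension. Density in Theorem A is in the $C^1$ topology only. We do not address the stochastic stability part of Palis' program.

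### Method

The main new tool is Proposition 2. It gives one deterministic perturbation *all* of whose Gibbs $u$-states behave as if independent noise were applied to the position and to the derivative. We use it to equalize the exponents in non-dominated bundles, adapting the method of Mañé, Bochi and Viana [BoV]. We then use it to lower exponents one bundle at a time, until a hyperbolic SRB measure obstructs the process. The use of zero-noise limits to produce SRB measures goes back to Cowieson and Young [CY]; see also [CMY].

## 2. Background

In a dominated splitting the stronger bundle is written first, and its dimension is the *index*. We write $\mathfrak m(A)=\|A^{-1}\|^{-1}$, $S_n\varphi$ for Birkhoff sums, and $\Lambda_V(f)$ for the maximal invariant set in $V$. The chain class of $p$ is $C(p)$. A *$u$-disc* is a ball in a strong unstable leaf, and $J^u_f=|\det Df|_{E^u}|$.

Our statements are local in $\mathrm{PH}$. We therefore work in a small neighborhood $\mathcal N$ of an arbitrary element, with an adapted smooth metric. There are $\gamma,\gamma_1,r_0>0$ such that, for all $g\in\mathcal N$:

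- $\|Dg^{-1}|_{E^u}\|\le e^{-\gamma}$ and $\|Dg^{\pm1}\|\le e^{\gamma_1}$;
- on $u$-discs of radius $2r_0$, leaf distance and ambient distance agree up to a factor $e^{\gamma/2}$, and $\log J^u_g$ varies by at most $\gamma/16$.

Embed $M$ isometrically in $\mathbb R^m$, with coordinate functions $\psi_1,\dots,\psi_m$. Then $\sum_b\nabla\psi_b\otimes d\psi_b=I$ on $TM$.

**Gibbs $u$-states.** Let $G(f)$ be the set of invariant probability measures whose entropy along the strong unstable foliation equals $\int\log J^u_f\,d\mu$. Let $G(f,V)$ consist of those supported in the compact set $V$. We use the following results [Y, HYY, CYZ, LY].

* **(G1)** $G(f)$ is nonempty, compact and convex. It contains almost every ergodic component of each of its members. The graph of $G$ is closed for the $C^1$ topology.
* **(G2)** If $f$ is $C^2$, then $G(f)$ is the set of invariant measures with absolutely continuous conditionals on strong unstable leaves. The density ratio between $y$ and $x$ is $\prod_{n\ge1}J^u_f(f^{-n}x)/J^u_f(f^{-n}y)$.
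* **(G3)** For almost every point of $M$, and of each $u$-disc, all limits of the empirical measures lie in $G(f)$. If $\varphi$ is continuous and $a>\max_{G(f)}\int\varphi\,d\mu$, then $\mathrm{Leb}_D\{S_n\varphi>an\}$ decays exponentially, uniformly over small $u$-discs $D$.

By (G3), every nonempty compact invariant $u$-saturated set carries a member of $G(f)$. Quasi-attractors are $u$-saturated, and every nonempty trapping set contains one.

**Generic properties** [BC, ABCDW]. For $C^1$-generic $f$ the following holds.

* **(R)** Each periodic point $p$ is hyperbolic, and $C(p)$ is its homoclinic class. Periodic orbits in one class with the same unstable dimension are homoclinically related. If $W^u(p)\subset C(p)$, then $C(p)$ is a quasi-attractor.

The condition $W^u(p_g)\subset C(p_g)$ on the continuation $p_g$ is closed in $g$. Boundaries of closed sets are nowhere dense, so we may add to (R) that this condition, when it holds for $f$, holds near $f$.

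**Invariant manifolds.** Let $F\oplus E$ be dominated over a compact invariant set $\Lambda$ of $f$. Extend it to thin cone fields near $\Lambda$.

* **(P1)** Let $\varphi$ be continuous, with $\varphi>\frac1N\log\|Df^N|_E\|$ on $\Lambda$. Let $g$ be $C^1$-close to $f$, and let $c>0$. Consider the points whose forward $g$-orbit stays near $\Lambda$ and satisfies $S_n\varphi\le C_1-cn$ for all $n$. They have stable discs tangent to the $E$-cone, of a size independent of the point and of $g$. If $g$ is $C^2$, this lamination is absolutely continuous. Unstable discs of uniform size exist likewise under backward contraction of $F$. See [BV, ABV, BDV].
* **(P2)** (Liao–Gan [Ga].) Suppose $x\in\Lambda$ and, for $1\le i\le q$,
$$\prod_{l<i}\|Df^N|_{E(f^{lN}x)}\|\le e^{-ci},\qquad \prod_{l=1}^{i}\mathfrak m(Df^N|_{F(f^{(q-l)N}x)})\ge e^{ci}.$$
If $d(x,f^{qN}x)$ is small enough, there is a hyperbolic periodic point as close to $x$ as desired, with unstable dimension $\dim F$. The size of its local stable manifold depends only on $c$ and $N$.
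* **(P3)** For an ergodic SRB measure $\nu$ of a $C^2$ diffeomorphism, almost every Pesin unstable manifold is *typical*: it lies in $\operatorname{supp}\nu$, and almost all its points are $\nu$-generic [LY].

We say that $\nu$ is *linked* to a hyperbolic periodic point $p$ if they have the same unstable dimension and a typical unstable manifold meets the stable manifold of the orbit of $p$ transversally.

## 3. Deterministic noise

### 3.1. Zero-noise limits

Let $f\in\mathrm{PH}$ be $C^2$ and let $V$ be compact. Define $Z(f,V)$ to be the set of limits
$$\mu=\lim_k\frac1{n_k}\sum_{j<n_k}(\Phi_{k,j}\circ\dots\circ\Phi_{k,1})_*\,m_{H_k},$$
where $m_{H_k}$ is normalized volume on $H_k$ and:

- $\Phi_{k,j}\to f$ in $C^2$, uniformly in $j$;
- $H_k$ occupies a fraction, bounded away from zero, of a ball of radius $s_k\to0$, with $\log(1/s_k)=o(n_k)$;
- the images of $H_k$ in the sum lie within $o(1)$ of $V$.

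These measures are $f$-invariant and supported in $V$.

**Lemma 1.** *Let $\mu\in Z(f,V)$.*

(a) *Then $\mu\in G(f,V)$. If $f$ is a transitive Anosov diffeomorphism, $\mu$ is its SRB measure.*

(b) *Suppose $\Lambda_V(f)$ has a dominated splitting $F\oplus E$, the exponents on $E$ are negative $\mu$-almost everywhere, and*
$$\frac1N\int\log\mathfrak m(Df^N|_F)\,d\mu>3\delta>0 .$$
*Then some ergodic $\nu\in G(f,V)$ is an SRB measure with exponents at least $2\delta$ on $F$ and negative exponents on $E$.*

*Proof.* We begin with (b), using the hyperbolic times of [ABV]. Discard a bounded number of initial and final iterates. The remaining orbits stay in a small neighborhood of $\Lambda_V(f)$, where thin $F$-cones are preserved. Cover the initial ball by parallel discs tangent to the $F$-cone, of radius comparable to $s_k$, extending well beyond the ball.

Extend $\frac1N\log\mathfrak m(Df^N|_F)$ continuously. On a definite fraction of $H_k$, its orbit average exceeds $3\delta$. For each such point, apply Pliss' lemma along a suitable residue class modulo $N$. A definite fraction of the times $j$ are then hyperbolic times with rate $5\delta/2$.

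At such a time, the image of the initial disc contains a disc $\Delta$ of fixed radius around the orbit point. This disc contracts backward at rate $2\delta$, has uniformly Hölder tangent planes, and has bounded volume distortion back to time zero. These are the estimates of [ABV, §2]. Their proofs use only the cone fields and uniform $C^2$ bounds, so they apply to our compositions. The preimage of $\Delta$ fits in the initial disc once $j\ge C\log(1/s_k)$, which excludes only $o(n_k)$ times.

For each initial disc and each $j$, cover the points at hyperbolic times by such discs, with bounded overlap. By bounded distortion, their contribution to the average is at most $C\int\mathrm{Leb}_\Delta\,dP_k(\Delta)$, where the measures $P_k$ have bounded mass. The discs form a $C^1$-precompact family. In the limit we obtain
$$0\ne\mu_0\le\mu,\qquad \mu_0\le C\int\mathrm{Leb}_\Delta\,dP(\Delta),$$
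where $\dim\Delta=\dim F$ and $\|Df^{-n}|_{T\Delta}\|\le Ce^{-2\delta n}$.

At a $\mu$-typical point of $\Delta$, there are therefore $\dim F$ exponents at least $2\delta$, and the others are negative. So $\Delta$ is open in the Pesin unstable manifold of that point. Thus $\mu_0$ has absolutely continuous unstable conditionals. The unstable conditionals of $\mu$ agree with those of its ergodic components, so a positive measure set of components are as claimed.

For (a), use the same argument with $F=E^u$. Every time is hyperbolic, so $\mu_0=\mu$. The limit discs are tangent to $E^u$, because all their backward iterates are tangent to its cone. In the Anosov case, take $F$ to be the full unstable bundle. ∎

### 3.2. The perturbation

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Fix a $C^2$ map $f\in\mathcal N$, a compact set $V$ and an open set $W\supset V$. Fix a smooth function $\Pi:\mathbb T\to\mathbb R$, smooth functions $\xi_1,\dots,\xi_w$ on $M$, and continuous vector fields $v_1,\dots,v_w$ supported in $W$. For $t\in\mathbb T^w$, put
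$$Y(x,t)=\sum_b\Pi'(t_b)\,v_b(x)\otimes d\xi_b(x),\qquad A(x,t)=Df(x)\,(I+Y(x,t)).$$
Assume that $\sup\|Y\|$ is small compared with the distance from $f$ to the complement of $\mathcal N$.

**Proposition 2.** *For small $\rho>0$ there are $C^\infty$ diffeomorphisms $g_\rho=f_\rho\circ h_\rho$ and maps $\Theta_\rho:M\to\mathbb T^w$ with the following properties as $\rho\to0$.*

(i) *$f_\rho\to f$ in $C^2$. The maps $h_\rho$ are supported in $W$ and tend to the identity in $C^0$. Uniformly in $x$,*
$$Dg_\rho(x)=A(x,\Theta_\rho(x))+o(1).$$

(ii) *Suppose $\mu_\rho\in G(g_\rho,V)$ and $\mu_\rho\to\mu$ along a sequence. Then $\mu$ lies in the closed convex hull of $Z(f,V)$, and hence in $G(f,V)$. The law of $\big(x,(\Theta_\rho(g_\rho^jx))_{j\in\mathbb Z}\big)$ under $\mu_\rho$ converges to $\mu\times\mathrm{Leb}^{\mathbb Z}$.*

*If $w=0$ and $f$ is $C^\infty$, we can arrange that $g_\rho\to f$ in $C^\infty$.*

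*Proof.* Fix an integer $r$ with $\gamma r/3>2\gamma_1+1$. Set
$$\ell=\rho^{1/2},\qquad s=e^{-|\log\rho|^{3/2}},\qquad n=\lceil(\log\rho)^2\rceil,\qquad\sigma=e^{-\gamma n/2}.$$
Constants $C$ are independent of $\rho$ and of all random choices.

**Step 1: a random diffeomorphism.** Choose smooth $f_\rho\to f$ in $C^2$, and smooth $v_b^\rho\to v_b$ in $C^0$ supported in $W$. Let the convergence be so slow that their $C^{r+1}$ norms are at most $|\log\rho|$. Let $\kappa$ be a smooth cutoff supported in $W$ and equal to $1$ near $V$. For $t\in\mathbb T^{w+m}$, define
$$h^t(x)=\exp_x\Big(\rho\sum_{b\le w}\Pi(t_b)v_b^\rho(x)+s\,\kappa(x)\sum_{a\le m}\sin(t_{w+a})\nabla\psi_a(x)\Big),\qquad \Phi_t=f_\rho\circ h^t .$$
Then $\Phi_t\to f$ in $C^2$, uniformly in $t$.

Take a maximal $\ell$-separated set of points $z\in M$. Choose bump functions $\chi_z$ equal to $1$ on $B(z,\ell)$, supported in $B(z,2\ell)$, with $\|D^q\chi_z\|\le C_q\ell^{-q}$. Let $\theta=(\theta_z)$ be independent uniform variables in $[0,2\pi]^{w+m}$. Put
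$$\Theta(x)=\rho^{-1}(\xi_1(x),\dots,\xi_w(x),0,\dots,0)+\sum_z\chi_z(x)\theta_z\pmod{2\pi},$$
$$h(x)=h^{\Theta(x)}(x),\qquad g=f_\rho\circ h .$$
Since $\rho/\ell\to0$, statement (i) holds for every $\theta$, with $\Theta_\rho$ the first $w$ coordinates of $\Theta$. Moreover $g\in\mathcal N$ and
$$\|D^qg\|\le C\rho^{1-q}\qquad(1\le q\le r+1).\tag{1}$$
The last assertion of the proposition follows by taking $f_\rho=f$, since $s\ell^{-q}\to0$ for every $q$. It remains to choose $\theta$.

**Step 2: independent noise.** Consider the chain $y_{j+1}=\Phi_{t_j}(y_j)$, with independent uniform $t_j$. To a sequence $(y_j,t_j)_{j<n}$ associate the measure
$$e=\frac1n\sum_{j<n}\delta_{(y_j;\,t_j,\dots,t_{n-1},0,0,\dots)}.$$
Use a metric with convex balls for weak convergence, and let $\widehat Z=\{\nu\times\mathrm{Leb}^{\mathbb N}:\nu\in Z(f,V)\}$. Call the sequence *$\tau$-bad* if all $y_j$ lie within $\rho$ of $V$ and $\operatorname{dist}(e,\widehat Z)\ge\tau$. We claim that for fixed $\tau>0$, the probability of this tends to zero, uniformly in $y_0$.

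For bounded functions $a$ and $b$ with $\int b=0$, the variables $a(y_j)b(t_j,\dots,t_{j+q})$ are orthogonal when their indices differ by more than $q$. So with probability tending to one, $e$ is close to the product of its $M$-marginal with $\mathrm{Leb}^{\mathbb N}$.

Suppose that, with probability bounded below along a sequence $\rho\to0$, the chain stays within $\rho$ of $V$ and this marginal is $\tau'$-far from $Z(f,V)$. Condition on all the noise except the last $m$ coordinates of $t_0$. After discarding an arbitrarily small fixed probability, $y_1$ has density at most $Cs^{-d}$ on a ball of radius $Cs$. So for some value of the conditioned noise, the offending points $y_1$ occupy a definite fraction of that ball.

By compactness, a subset of definite relative volume has all its empirical measures in one ball of diameter $\tau'/2$. As $\log(1/s)=o(n)$, any limit of their averages belongs to $Z(f,V)$. This contradiction proves the claim.

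Now let $\tau=\tau(\rho)\to0$ so slowly that
$$\beta:=\sup_{y_0}\mathbb P(\tau\text{-bad})\to0,$$
and so that changing each entry of a sequence by at most $\rho$ moves $e$ by less than $\tau$. Let $\mathcal B_g$ be the set of $x$ such that $g^jx\in V$ for $j<n$ and $(g^jx,\Theta(g^jx))_{j<n}$ is $2\tau$-bad.

**Step 3: two properties of $u$-discs.** In charts rescaled by $1/\rho$, (1) is a uniform $C^{r+1}$ bound. By the strong unstable manifold theorem, the leaf through any point has a local parametrization $\Gamma_0$ with $D\Gamma_0(0)$ isometric and $\|D^q\Gamma_0\|\le C\rho^{1-q}$. Put $\Gamma(v)=\Gamma_0(\sigma v)$ for $|v|\le2$. Let $m_\Gamma$ be the image under $\Gamma$ of normalized Lebesgue measure on the unit ball $\mathbb D\subset\mathbb R^u$.

The degree $r$ Taylor polynomial of $\Gamma$, in a fixed finite atlas, has error at most $C(\sigma/\rho)^{r+1}$. Rounding its coefficients gives the first property:

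> (2) There is a family $\mathcal P$ of at most $e^{Cn}$ maps $\mathbb D\to M$, independent of $\theta$, such that every $\Gamma$ is within $e^{-2\gamma_1n}\rho^3$ of some $P\in\mathcal P$.

For the second, let $n\le j<2n$, and let $\Psi$ be either a constant map or $g^{-q}$ with $q\ge1$. We claim that
$$m_\Gamma\{x:\ d(g^jx,\Psi(g^jx))\le5\ell\}\le C\rho^{3/8}.\tag{3}$$
Cover $g^j\Gamma(\mathbb D)$ with bounded overlap by $u$-discs of radius $r_0$ centered in it. Their preimages lie in $\Gamma(2\mathbb D)$, since $e^{-\gamma n}\ll\sigma$. If two points $y,y'$ of one such disc are within $5\ell$ of their images under $\Psi$, then
$$d(y,y')\le10\ell+e^{-\gamma/2}d(y,y').$$
So such points have relative volume at most $C\ell$ in the disc.

It remains to bound the logarithmic volume distortion of $g^{-j}$ on the disc. Each of the first $\frac2\gamma|\log\rho|$ iterates contributes at most $\gamma/16$. After these, the diameter is $O(\rho^2)$ and decreases geometrically, while $\log J^u_g$ is $C/\rho$-Lipschitz along leaves. The distortion is therefore at most $C\rho^{-1/8}$, and (3) follows.

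**Step 4: choosing $\theta$.** Fix $P\in\mathcal P$ and let $k=n^2$. Choose $v^1,\dots,v^k\in\mathbb D$ uniformly, independently of each other and of $\theta$. Examine the points $g^jP(v^i)$, $0\le j<2n$, one orbit after another. At each point, reveal the variables $\theta_z$ with $z$ within $2\ell$ of it.

Call a point *fresh* if it is more than $4\ell$ from all earlier points. At a fresh point $y$, some unrevealed $\theta_z$ has $\chi_z(y)=1$. Thus $\Theta(y)$ is uniform, conditionally on the past.

Let $\mathcal E_i$ be the event that the points of the $i$th orbit with $n\le j<2n$ are all fresh and, with their phases $\Theta$, form a $\tau$-bad sequence. As long as these points are fresh, they follow the chain of Step 2. Hence
$$\mathbb P(\mathcal E_1\cap\dots\cap\mathcal E_k)\le\beta^k .$$
Put $\eta=\max(4\beta,\rho^{1/4})$. By Markov's inequality, the bound
$$\mathbb P(\mathcal E_1\cap\dots\cap\mathcal E_k\mid\theta)<(\eta/2)^k\tag{4}$$
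fails with probability at most $2^{-k}$. Since $e^{Cn}2^{-n^2}<1$, we can fix $\theta$ satisfying (4) for every $P\in\mathcal P$. This defines $g_\rho=g$.

We claim that $m_\Gamma(g^{-n}\mathcal B_g)<\eta$ for every $\Gamma$. Suppose not, and take $P$ as in (2). The orbits of $P(v)$ and $\Gamma(v)$, and their phases, stay within $\rho$ of each other for $2n$ steps. Whatever the previous samples were, (3) shows that $\mathcal E_i$ has conditional probability at least
$$\eta-Ckn^2\rho^{3/8}\ge\eta/2 .$$
This contradicts (4).

**Step 5: conclusion.** Let $\mu_\rho\in G(g_\rho,V)$. By (G2), its conditional densities vary by a factor $1+o(1)$ on $u$-discs of radius $\sigma$. So by Step 4, $g^{-n}\mathcal B_g$ has relative conditional measure at most $C\eta$ in every $u$-disc of radius $\sigma/2$. Averaging over the centers of these discs gives
$$\mu_\rho(\mathcal B_g)=\mu_\rho(g^{-n}\mathcal B_g)\le C\eta\to0 .$$
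By invariance, the law of $x$ and its forward phases equals $\int e\,d\mu_\rho$ up to $o(1)$. Its limits therefore lie in the closed convex hull of $\widehat Z$. Invariance also gives the two-sided statement. ∎

## 4. Admissible families

We shall apply the same argument to several compact sets that depend on the map.

Let $\mathcal U\subset\mathcal N$ be open. A family of compact sets $X(f)$, $f\in\mathcal U$, is *admissible* if the following holds. Given $f_0\in\mathcal U$ and a neighborhood $V_0$ of $X(f_0)$, there are a compact set $V\subset V_0$ and an open set $W\supset V$ such that, for every $f$ near $f_0$:

> If $g_n=f_n\circ h_n\in\mathcal U$, where $f_n\to f$ in $C^1$, $h_n\to\mathrm{id}$ in $C^0$ and $h_n$ is supported in $W$, then $X(g_n)\subset V$ for large $n$.

Admissible families are upper semicontinuous. Constant families are admissible, and so is the intersection of an admissible family with a fixed compact set.

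Write $G_X(f)=G(f,X(f))$. We will use two facts repeatedly.

- The graph of $G_X$ is closed. Also, $G(f,V_0)$ lies in any prescribed neighborhood of $G_X(f_0)$ when $V_0$ is a small compact neighborhood of $X(f_0)$ and $f$ is close to $f_0$.
- If Proposition 2 is applied with the sets $V,W$ above, and $g_\rho\in\mathcal U$, then $G_X(g_\rho)\subset G(g_\rho,V)$ for small $\rho$.

The next two sections prove the following statement.

**Proposition 3.** *Let $X$ be admissible on a nonempty open set $\mathcal U$, with $G_X(f)\neq\emptyset$ for all $f\in\mathcal U$. Then every residual subset of $\mathcal U$ contains a map $f_0$ for which there is an integer $j_0$ with the following property.*

*For every sequence of $C^2$ diffeomorphisms $f_n\to f_0$ in $C^1$, the map $f_0$ has a periodic point $p$ of unstable dimension $j_0$ such that:*

(a) *$Q=C(p)$ is a quasi-attractor contained in $X(f_0)$;*

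(b) *$Q$ has a dominated splitting $F\oplus E$ of index $j_0$, and all measures in $G(f_0,Q)$ have only negative exponents on $E$;*

(c) *infinitely many $f_n$ have an ergodic hyperbolic SRB measure linked to $p_{f_n}$.*

The set of $f$ with $G_X(f)\neq\emptyset$ is closed, so we obtain:

**Corollary 4.** *If $X$ is admissible and no $X(f)$ contains a quasi-attractor, then $G_X(f)=\emptyset$ on an open and dense subset of $\mathcal U$.*

**A reduction.** Consider all pairs consisting of a nonempty open set $\mathcal U'\subset\mathcal U$ and a compact set $K'$, such that $G_{X\cap K'}$ is nonempty throughout $\mathcal U'$. For each pair, count the indices at which $\Lambda_{X(f)\cap K'}(f)$ is dominated for all $f\in\mathcal U'$. Replace $(\mathcal U,X)$ by a pair $(\mathcal U',X\cap K')$ maximizing this count. Write the indices, together with $0$ and $d$, as
$$\mathcal I=\{0=d_0<d_1<\dots<d_k=d\}.$$
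This set contains $u$. We then have:

> (5) For generic $f\in\mathcal U$, no measure in $G_X(f)$ has a support that is dominated at an index outside $\mathcal I$.

Indeed, let $K''$ range over finite unions of closed balls from a countable base. A generic $f$ avoids the boundaries of all the closed sets $\{G_{X\cap K''}\ne\emptyset\}$. If (5) failed at such an $f$, a small neighborhood $K''$ of the offending support would contradict maximality.

Shrinking $\mathcal U$, we find a compact set $K$ containing every $X(f)$ in its interior, such that $\Lambda_K(f)$ has a dominated splitting $E_1\oplus\dots\oplus E_k$ with these indices. We may assume that this splitting has uniform constants and is uniformly close to a fixed continuous splitting.

Let $L_j(f,\mu)$ be the integral of the sum of the $j$ largest Lyapunov exponents. It is upper semicontinuous in $(f,\mu)$. For measures supported in $K$, the mean exponent
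$$J_i(f,\mu)=\frac1{\dim E_i}\int\log|\det Df|_{E_i}|\,d\mu$$
is continuous.

## 5. Equalizing the exponents in each bundle

**Proposition 5.** *For generic $f\in\mathcal U$, every ergodic $\mu\in G_X(f)$ has all its exponents on $E_i$ equal to $J_i(f,\mu)$, for every $i$.*

Fix $j\notin\mathcal I$ and $0<\alpha<1/2$. A two-sided sequence of linear isomorphisms is *$\alpha$-tame* if it has an invariant splitting $F_n\oplus E_n$ with $\dim F_n=j$ such that, for all $n$ and all $q\ge0$,
$$\sin\angle(F_n,E_n)\ge\alpha,\qquad\|A^q_n|_{E_n}\|\le\alpha^{-2}\,\mathfrak m(A^q_n|_{F_n}).\tag{6}$$
Here $A_n^q$ is the product of $q$ terms starting at time $n$. A point is $\alpha$-tame if the sequence of derivatives along its orbit is. This is a closed condition on $(f,x)$.

**Lemma 6.** *For $f$ in an open and dense subset of $\mathcal U$, no measure in $G_X(f)$ is carried by $\alpha$-tame points.*

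*Proof.* Openness follows from closedness of tameness and of the graph of $G_X$.

For density, let $f_0$ satisfy (5), let $\varepsilon$ be small, and choose $\tau>0$ with $e^\tau-1\le\alpha\varepsilon$. Call a point *strongly tame* if (6) holds with $\alpha^{-2}e^{-\tau q}$ in place of $\alpha^{-2}$. This condition is closed and implies domination of index $j$. So for small $V_0$ and $C^2$ maps $f$ near $f_0$, no measure in $G(f,V_0)$ is carried by strongly tame points.

Apply Proposition 2 to such an $f$, with $\Pi=\sin$ and with the $m^2$ pairs $(v,\xi)=(\varepsilon\nabla\psi_a,\psi_b)$, cutting off the fields outside $V$. For $x\in V$, the values of $Y(x,\cdot)$ include every endomorphism of norm at most $\varepsilon$.

Suppose that, along a sequence $\rho\to0$, some $\mu_\rho\in G_X(g_\rho)$ is carried by tame points. Let $\mu\in G(f,V)$ be a limit, and let $x\in\operatorname{supp}\mu$. Since $\mathrm{Leb}^{\mathbb Z}$ has full support, Proposition 2(ii) shows that *every* sequence $Df(f^nx)(I+Y_n)$ with $\|Y_n\|\le\varepsilon$ is tame.

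Let $F_n\oplus E_n$ be a tame splitting for the unperturbed sequence, and fix an interval of $q$ consecutive times. Perturb the sequence by leaving it unchanged on $E_n$, and multiplying it on $F_n$ by $e^{-\tau}$ during this interval and by $e^\tau$ at all other times. This perturbation has size at most $\varepsilon$. So the new sequence $\tilde A$ has a tame splitting $F'_n\oplus E'_n$.

We claim that $E'_0=E_0$. Otherwise take $v\in E'_0\setminus E_0$. The angle bound gives
$$|\tilde A^n_0v|\ge c\,\mathfrak m(\tilde A_0^n|_{F_0})\gg\|\tilde A_0^n|_{E_0}\|\qquad(n\to\infty).$$
By (6) for the new splitting, every unit vector in $F'_0\oplus\mathbb Rv$ has image of length at least $c'|\tilde A_0^nv|$. But this space has dimension $j+1$, so it meets $E_0$ nontrivially. This is a contradiction. Reversing time gives $F'_0=F_0$.

Now (6) for $\tilde A$ on the chosen interval is the strong inequality for $Df$ on that interval. The interval was arbitrary, so every $x\in\operatorname{supp}\mu$ is strongly tame, a contradiction. Hence $g_\rho$ has the required property for small $\rho$. ∎

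*Proof of Proposition 5.* Let $j\mapsto\bar L_j$ be the piecewise linear interpolation of the values $L_j$, $j\in\mathcal I$. Put
$$\zeta_j(f)=\max_{\mu\in G_X(f)}\big(L_j-\bar L_j\big)(f,\mu)\ \ge0 .$$
These functions are upper semicontinuous. Let $f_0$ be a continuity point of all of them that satisfies Lemma 6 for all $j\notin\mathcal I$ and all rational $\alpha$. We prove that, for $j\notin\mathcal I$,
$$\zeta_j(f_0)\le T:=\tfrac12\big(\zeta_{j-1}(f_0)+\zeta_{j+1}(f_0)\big).\tag{7}$$
Since $\zeta_j=0$ for $j\in\mathcal I$, this convexity forces every $\zeta_j(f_0)$ to vanish, which is the assertion.

Choose a continuous function $\varphi$ on $M$ with $\bar L_j(f_0,\mu)=\int\varphi\,d\mu$ for measures supported in $K$. Fix $\eta>0$. Take $\varepsilon$ so small that $\bar L_j(g,\mu)\ge\int\varphi\,d\mu-\eta$ for such measures whenever $g$ is $O(\varepsilon)$-close to $f_0$. Choose $\Pi$ with $\Pi'=1$ on a subset of $\mathbb T$ of probability at least $1-\eta/m$. Finally, choose a rational $\alpha$ with $3\alpha\sup|\Pi'|\le\varepsilon$.

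Call the orbit segment of length $n$ starting at $x$ *good* if there are endomorphisms $Y_0,\dots,Y_{n-1}$ of norm less than $3\alpha$, at most two of them nonzero, such that
$$\log\big\|\wedge^j\big(Df(I+Y_{n-1})\cdots Df(I+Y_0)\big)\big\|<S_n\varphi(x)+n(T+\eta).$$
This is an open condition on $(f,x)$.

**Step 1: for ergodic $\mu\in G_X(f_0)$, almost every point starts a good segment.** We have $\frac12(L_{j-1}+L_{j+1})\le\int\varphi\,d\mu+T$. If the exponents satisfy $\lambda_j=\lambda_{j+1}$, the left side equals $L_j$, and no perturbation is needed.

Otherwise let $F\oplus E$ be the Oseledets splitting of index $j$. By Lemma 6, it violates (6) at a positive measure set of points $y$. At such a point we can send a nonzero vector of $F$ into $E$:

- If the angle condition fails, one perturbation of norm less than $\alpha$ suffices. Put $q=0$.
- Otherwise there are unit vectors $v\in F(y)$ and $v'\in E(y)$ with $|Df_0^qv'|>\alpha^{-2}|Df_0^qv|$. First send $v$ to $v+\alpha v'$. After $q$ steps, a perturbation of norm at most $\alpha/(1-\alpha)$ sends its image into $E$.

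The $j$th exterior power of the resulting map sends $\wedge^jF$ into the invariant hyperplane $E\wedge(\wedge^{j-1}TM)$. The top exponent of this hyperplane is $L_j-(\lambda_j-\lambda_{j+1})$.

Restrict $y$ to a positive measure set on which $q$ is constant and the forward Oseledets estimates from $f_0^qy$ are uniform. Almost every $x$ visits this set at arbitrarily large times $n_1$. Perturb there, and take $n=2n_1+q$. Decompose any $j$-vector at $x$ along $\wedge^jF$ and the hyperplane. The first component lies in the hyperplane during the last $n_1$ steps, and the second during the first $n_1$ steps. So, up to an arbitrarily small error, the growth rate is at most
$$L_j-\tfrac12(\lambda_j-\lambda_{j+1})=\tfrac12(L_{j-1}+L_{j+1}).$$
The segment is therefore good. This is the estimate of [BoV].

By compactness of $G_X(f_0)$ and openness of goodness, there are $N$ and a compact set $\Omega$ with the following properties, for small $V_0$ and all $f$ near $f_0$. Every point of $\Omega$ starts a good segment of length at most $N$, and $\mu(\Omega)>1-\eta$ for all $\mu\in G(f,V_0)$. Take $V,W$ from admissibility, and fix such an $f$ of class $C^2$.

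**Step 2: one perturbation field for all measures.** Call a set *regular* if its boundary is null for every member of $G(f)$. Regular sets form an invariant algebra. By (G2), it contains small boxes whose faces are transverse to $E^u$. Also by (G2), periodic points form a null set, since each leaf contains at most one.

Cover $\Omega$ by finitely many disjoint regular *pieces*. On each piece, use good segments with a fixed length, fixed perturbation times, and perturbations depending continuously on the point.

Take $N'>N/\eta$. Choose a compact set $\Omega'$, of measure greater than $1-\eta$ for every member of $G(f)$, with no points of period at most $N'$. Cover it by regular sets $R_1,\dots,R_l$, each disjoint from its first $N'$ iterates. Define
$$B_0=\emptyset,\qquad B_i=B_{i-1}\cup\Big(R_i\setminus\bigcup_{|q|\le N'}f^qB_{i-1}\Big).$$
Visits to $B_l$ are more than $N'$ apart, and every visit to $\Omega'$ is within time $N'$ of one.

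Assign each time within $N'$ of a visit to $B_l$ to the nearest such visit, taking the earlier one in a tie. This produces disjoint time intervals of lengths between $N'$ and $2N'+1$. Scan each interval from left to right. If the current point is in a piece and its good segment fits in the interval, select that segment and jump to its end. Otherwise advance one step. For every $\mu\in G(f,V)$, the times outside the selected segments have mean frequency at most $3\eta$.

Let $Y(x)$ be the perturbation prescribed at $x$ by the selected segments, and zero elsewhere. The rule depends on a bounded itinerary through finitely many regular sets. So $Y$ is continuous off a closed set that is null for every member of $G(f)$.

Multiply $Y$ by a cutoff to make it continuous and supported in $W$. By compactness, this need only change it on a set of measure less than $\eta/N$ for all $\mu\in G(f,V)$. The segments affected occupy mean frequency at most $\eta$.

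**Step 3: realization.** Apply Proposition 2 with $v_b=Y\nabla\psi_b$ and $\xi_b=\psi_b$. The perturbation has size at most $\varepsilon$. Where $Y(x)=0$ we have $A(x,t)=Df(x)$. Elsewhere, $A(x,t)=Df(x)(I+Y(x))$ with probability at least $1-\eta$. So each remaining segment is realized exactly with probability at least $1-2\eta$.

By submultiplicativity, for every $\mu\in G(f,V)$ the integrated top exponent of $\wedge^jA$ over $\mu\times\mathrm{Leb}^{\mathbb Z}$ is at most
$$\int\varphi\,d\mu+T+C\eta ,$$
where $C$ is independent of $\eta$ and $\varepsilon$. This exponent is an infimum of finite-time integrals. Proposition 2(ii) therefore gives
$$\limsup_{\rho\to0}\zeta_j(g_\rho)\le T+(C+1)\eta .$$
The maps $g_\rho$ can be taken arbitrarily $C^1$-close to $f_0$. Continuity of $\zeta_j$ at $f_0$ now gives (7). ∎

## 6. Lowering exponents: proof of Proposition 3

Choose the least $i$ for which some nonempty open subset of $\mathcal U$ satisfies
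$$J_{i+1}(f,\mu)<0\quad\text{for all }\mu\in G_X(f).$$
The condition is void for $i=k$. We have $i\ge1$, because $E_1\subset E^u$. Replace $\mathcal U$ by this open subset. The corresponding condition on $J_i$ is open, so minimality gives:

> (8) Every $f\in\mathcal U$ has a measure $\mu\in G_X(f)$ with $J_i(f,\mu)\ge0$.

Put $F=E_1\oplus\dots\oplus E_i$, $E=E_{i+1}\oplus\dots\oplus E_k$ and $j_0=d_i$. Take $f_0$ in the given residual set, satisfying (R) and Proposition 5. Fix $\varepsilon<1/2$ small compared with the distance from $f_0$ to the complement of $\mathcal U$. Put $\delta=\varepsilon^2/(40m)$.

For $\mu\in G_X(f_0)$, Proposition 5 shows that along powers of two,
$$\frac1N\int\log\mathfrak m(Df_0^N|_F)\,d\mu\uparrow J_i,\qquad\frac1N\int\log\|Df_0^N|_E\|\,d\mu\downarrow J_{i+1}.$$
By Dini's theorem, the convergence is uniform. So there is $N$ such that, for small $V_0$, all $f$ near $f_0$ and all $\mu\in G(f,V_0)$,
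$$\frac1N\int\log\mathfrak m(Df^N|_F)\,d\mu>J_i(f,\mu)-\delta,\qquad\int\log\|Df^N|_E\|\,d\mu<0.\tag{9}$$
Applied to ergodic components, the second inequality shows that all exponents on $E$ are negative.

**Step 1: every $C^2$ map $f$ near $f_0$ has an SRB measure in $V_0$.** Take $V,W$ from admissibility. Let $P(x)$ be the orthogonal projection onto $E_i(x)$ for $x\in\Lambda_V(f)$. Extend $P$ continuously, with norm at most one and support in $W$. Apply Proposition 2 with
$$\Pi=\sin,\qquad \xi_b=\psi_b,\qquad v_b=\varepsilon a_b,\quad\text{where }a_b=P\nabla\psi_b .$$
Then $g_\rho\in\mathcal U$. Over $\Lambda_V(f)$, the map $I+Y(x,t)$ preserves $E_i(x)$. Its restriction there is $I+\varepsilon B$, where $B=\sum_b\cos t_b\,a_b\otimes a_b$ is symmetric and has norm at most one.

We have $\log(1+z)\le z-z^2/4$ for $|z|\le1/2$, and $\sum_b|a_b|^2=\dim E_i$. Hence
$$\int\log\det(I+\varepsilon B)\,dt\le-\frac{\varepsilon^2}8\sum_b|a_b|^4\le-5\delta\dim E_i.\tag{10}$$

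The $i$th bundle of $g_\rho$ converges uniformly on $\Lambda_V(g_\rho)$ to that of $f$. Indeed, any limit of orbits, phases and splittings of $g_\rho$ gives a dominated splitting $E'_1\oplus\dots\oplus E_k'$ for a sequence $A(f^nx,t_n)$. The bundle $E_i$ of $f$ is invariant under this sequence and stays close to $E_i'$ at all times. Domination forces $E_i=E'_i$.

By (8), choose $\mu_\rho\in G_X(g_\rho)$ with $J_i(g_\rho,\mu_\rho)\ge0$, and let $\mu$ be a limit. Proposition 2(ii) and (10) give $J_i(f,\mu)\ge5\delta$. So some member of $Z(f,V)$ has $J_i>4\delta$.

By (9) and Lemma 1, there is an ergodic hyperbolic SRB measure $\nu\in G(f,V)$ of unstable dimension $j_0$ with $J_i(f,\nu)\ge2\delta$. By (9) again,
$$\frac1N\int\log\mathfrak m(Df^N|_F)\,d\nu\ge\delta.\tag{11}$$

**Step 2: passing to the limit.** The constants $N$ and $\delta$ do not change when $V_0$ shrinks. Given $f_n\to f_0$, we therefore obtain such measures $\nu_n$ supported in neighborhoods shrinking to $X(f_0)$. Pass to a subsequence along which $\nu_n\to\nu_\infty\in G_X(f_0)$ and the supports converge to a set $\Lambda\subset X(f_0)$. This set is invariant and chain transitive for $f_0$.

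By (11) and the maximal ergodic theorem, the points satisfying
$$\prod_{l=1}^q\mathfrak m\big(Df_n^N|_{F(f_n^{-lN}x)}\big)\ge e^{qN\delta/2}\qquad\text{for all }q\ge1\tag{12}$$
have $\nu_n$-measure bounded away from zero. Let $P_n$ consist of those whose unstable manifold is typical. They have unstable discs of uniform radius, tangent to $F$ and contained in $\operatorname{supp}\nu_n$.

Let $P_\infty$ be a Hausdorff limit of the sets $\overline{P_n}$. Then $\nu_\infty(P_\infty)>0$. Each $z\in P_\infty$ satisfies (12) for $f_0$. It is also the center of a disc $\Delta(z)\subset\Lambda$ that is a $C^1$ limit of typical unstable discs.

The exponents of $\nu_\infty$ on $E$ are negative. After replacing $N$ by a large multiple, a positive measure subset of $P_\infty$ therefore satisfies the forward contraction inequalities in (P2) for all times. Choose a point $z$ that returns to this subset, under $f_0^N$, arbitrarily close to itself. By (P2), there is a periodic point $p$ of unstable dimension $j_0$ whose stable manifold crosses $\Delta(z)$ transversally.

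This crossing persists, which gives (c). The inclination lemma gives $W^u(p)\subset\Lambda$, and chain transitivity gives $\Lambda\subset C(p)$. By (R), $C(p)$ is a quasi-attractor. Being the homoclinic class of $p$, it lies in $\Lambda$. This gives (a), and (b) follows from (9). ∎

## 7. The basin of a quasi-attractor

**Lemma 7.** *For generic $f$ and every periodic point $p$, each measure in $G(f,C(p))$ has support $C(p)$.*

*Proof.* Let $\mathcal U$ be a small open set on which $p$ has a continuation $p_g$, the only point of its period in some fixed closed ball. Let $B$ be an open ball meeting the homoclinic class of $p_g$ for every $g\in\mathcal U$.

On $\mathcal U$, the point $p_g$ is continuous and $C(p_g)$ is upper semicontinuous for the $C^0$ topology. Hence $X(g)=C(p_g)\setminus B$ is admissible, with $W=M$. It is a proper subset of a chain class, so it contains no quasi-attractor. Apply Corollary 4 to countably many choices of $\mathcal U$, $p$ and $B$, and use (R). ∎

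**Lemma 8.** *Let $f_0$ satisfy (R) and Lemma 7. Let $p$ and the quasi-attractor $Q=C(p)$ be as in Proposition 3(a),(b). Then $Q$ has arbitrarily small trapping neighborhoods $U$ such that, for all $g$ near $f_0$:*

1. *$C(p_g)$ is the only quasi-attractor in $U$.*
2. *If $g$ is $C^2$ and has an ergodic SRB measure $\nu$ linked to $p_g$, then almost every point of $U$ is forward asymptotic to a $\nu$-generic point of $\operatorname{supp}\nu$.*

*Proof.* By compactness of $G(f_0,Q)$, there are $N$ and a continuous $\varphi$ with $\varphi>\frac1N\log\|Df_0^N|_E\|$ on $Q$, whose integral is negative on $G(f_0,Q)$. Take a small trapping neighborhood $U_0$ of $Q$ on which (P1) applies, and such that the integral remains negative on $G(f_0,\overline{U_0})$. Modify $\varphi$ outside $U_0$ so that it equals $-1$ outside $f_0^{-1}U_0$. Then, for some $c>0$, we have $\int\varphi\,d\mu<-3c$ for all $\mu\in G(f_0)$.

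*Uniform large deviations.* Put $\psi=t(\varphi+c)$ with $t>0$ small. Let $R_g(n)$ be the supremum of $\int_De^{S_n\psi}$ over the $u$-discs $D$ of $g$ of radius $a$. By (G3), $R_{f_0}(n)\le Ce^{-bn}$, with $b>0$ independent of the small radius $a$.

Fix $a$ so small that $\psi$ and $\log J^u_g$ vary by less than $b/4$ on sets of diameter $4a$, for all $g$ near $f_0$. Also require the $u$-disc of radius $2a$ about $p$ to lie in $W^u_{\rm loc}(p)$.

Cover $g^qD$ by discs of radius $a$ whose half-size discs are disjoint, and change variables. This gives
$$R_g(n+q)\le C_ae^{bq/2}R_g(q)\,R_g(n).$$
For some large $q$, the coefficient of $R_g(n)$ is less than $1/2$ at $f_0$, and hence near $f_0$. So $R_g(n)$ decays exponentially, uniformly in $g$. By Markov's inequality, there is $C_1$ such that at least half of every $u$-disc of radius $a$ satisfies
$$S_n\varphi\le C_1-cn\quad\text{for all }n.\tag{13}$$

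Let $\Sigma_g$ be the set of points of $U_0$ that satisfy (13) and whose stable disc crosses $W^u_{\rm loc}(p_g)$ transversally. These stable discs have uniform size, by (P1). So there is a ball $B$ about $p$ such that, for $g$ near $f_0$:

> (14) Every $u$-disc of radius $a$ centered in $B$ has at least half its volume in $\Sigma_g$.

By Lemma 7, $G(f_0,Q\setminus B)=\emptyset$. So for every sufficiently small trapping neighborhood $U\subset U_0$ of $Q$, and $g$ near $f_0$, every measure in $G(g,\overline U)$ gives positive mass to $B$.

*Proof of 1.* A quasi-attractor $Q'\subset U$ carries such a measure, so it meets $B$. It is $u$-saturated, so by (14) it contains a point of $\Sigma_g$. By (R), $W^u(p_g)\subset C(p_g)$. The $\omega$-limit set of that point therefore lies in both $Q'$ and $C(p_g)$, and the two classes coincide.

*Proof of 2.* We first show that almost every point of each $u$-disc in $U$ eventually enters $\Sigma_g$. Otherwise there is a compact subset $H$ of the disc, of positive leaf volume, that never does. By (G3), almost every point of $H$ visits $B$ with positive lower frequency. So $\mathrm{Leb}(H\cap g^{-n}B)$ is bounded below for infinitely many $n$.

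For these $n$, take a maximal disjoint family of $u$-discs of radius $a$ centered in $g^nH\cap B$. By bounded distortion and (14), the preimages of their intersections with $\Sigma_g$ have total volume bounded below. These preimages are disjoint from $H$, yet they lie in neighborhoods shrinking to $H$. This is a contradiction.

By absolute continuity of the strong unstable foliation, almost every point of $U$ enters $\Sigma_g$. By the inclination lemma, $W^u_{\rm loc}(p_g)$ is the $C^1$ limit of a sequence of discs in typical unstable manifolds of $\nu$. The stable disc of each point of $\Sigma_g$ crosses one of these discs. By absolute continuity in (P1), for almost every point of $\Sigma_g$ the crossing point is $\nu$-generic. ∎

## 8. Proofs of the theorems

### Proof of Theorem A

**Finiteness.** Call an open set $U$ *settled* for $f$ if, for every $g$ near $f$, it is trapping and contains exactly one quasi-attractor. Let $X(f)$ be the complement of the union of the settled sets.

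We check that $X$ is admissible. Given $f_0$ and an open neighborhood $V_0$ of $X(f_0)$, cover $M\setminus V_0$ by finitely many settled sets $U_i$. Choose compact sets $C_i\subset U_i$ with $f_0(\overline{U_i})\subset\operatorname{int}C_i$. Put
$$V=M\setminus\bigcup U_i,\qquad W=M\setminus\bigcup C_i .$$
Let $g_n=f_n\circ h_n$ be as in the definition, with $n$ large. If $g$ is close to $g_n$, then $g\circ h_n^{-1}$ is close to $f_n$. The maps $g$ and $g\circ h_n^{-1}$ agree on $C_i$, and both send $\overline{U_i}$ into its interior. They therefore have the same quasi-attractors in $U_i$. So $U_i$ is settled for $g_n$, and $X(g_n)\subset V$.

Suppose $G_X$ were nonempty throughout an open set. Proposition 3 would give a quasi-attractor $Q\subset X(f_0)$, and Lemma 8 would give a settled neighborhood of $Q$. This is absurd. Hence $G_X(f)=\emptyset$ on an open and dense set.

For such an $f$, compactness gives finitely many settled sets whose union has a complement carrying no member of $G(f)$. This persists near $f$. Every quasi-attractor of a nearby map thus meets one of these sets, and so lies in it. In particular $f$ has finitely many quasi-attractors.

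Choose disjoint trapping neighborhoods $U_1,\dots,U_s$ of them. Take each to be contained in all the chosen settled sets that contain its quasi-attractor. On a neighborhood $\mathcal U$ of $f$, each $U_i$ contains exactly one quasi-attractor, and there are no others.

**Physical measures.** Apply Proposition 3 to the constant family $\overline{U_1}$, with $f_0$ satisfying (R) and Lemma 7. Any approximating sequence gives a point $p$ and a quasi-attractor $Q=C(p)$. Lemma 8 gives a trapping set $U_1'\subset U_1$.

We claim that every $C^2$ map $g$ near $f_0$ has an ergodic hyperbolic SRB measure linked to $p_g$. Otherwise, apply Proposition 3 to a sequence of counterexamples. It gives a periodic point $p'$ of the same unstable dimension, and $C(p')=Q$ by uniqueness. By (R), the orbits of $p'$ and $p$ are homoclinically related, and this persists near $f_0$. The measures in (c) are then linked to the continuation of $p$, a contradiction.

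Shrink $\mathcal U$ to a small neighborhood of $f_0$, and repeat for $U_2,\dots,U_s$. On the resulting open set, $M\setminus\bigcup U_i'$ contains no quasi-attractor. By Corollary 4, after shrinking once more, it carries no member of $G(g)$. By (G3), almost every orbit enters $\bigcup U'_i$. Lemma 8(2) now gives statement 2.

We have found, inside an arbitrary nonempty open subset of $\mathrm{PH}$, a nonempty open set on which the theorem holds. Let $\mathcal O$ be the union of these sets. ∎

### Proof of Theorem B

On each open set just constructed, the quasi-attractor in $U_i'$ is $C(p_g)$ for a periodic point $p_g$. Generically it is a homoclinic class.

Suppose a ball $B$ meets this homoclinic class for all $g$ in a smaller open set. Then $\overline{U'_i}\setminus B$ contains no quasi-attractor, and Corollary 4 applies to this constant family. Using countably many balls and open sets, we find that for generic $f$ the support of every measure in $G(f,\overline{U_i'})$ contains $C(p_f)$.

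Every ergodic member of $G(f)$ is supported in some $U_i'$. So every nonempty compact invariant $u$-saturated set contains a quasi-attractor. Quasi-attractors are $u$-saturated and pairwise disjoint, so they are exactly the minimal such sets. If $f$ is transitive, $M$ is the only one. ∎

### Proof of Theorem C

By (G1), the condition $\operatorname{diam}G(f)<1/k$ is open. It is also $C^r$-dense among transitive Anosov maps in $\mathrm{PH}$. To see this, approximate by a $C^\infty$ map $f$, and apply Proposition 2 with $w=0$ and $V=W=M$. Then $g_\rho\to f$ in $C^\infty$. By Lemma 1(a), $G(g_\rho)$ shrinks to the SRB measure of $f$.

So $G(f)$ is a single measure for $C^r$-generic $f$. By (G3), it is the SRB measure. ∎
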